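\documentclass[a4paper,12pt]{article}
\usepackage{a4wide}
\usepackage{amsfonts,amsmath,amssymb}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\allowdisplaybreaks

\newcommand{\E}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\rk}{rk}

\begin{document}
\title{\bf On the Pe\l czy\'nski--Rosenthal problem for finite dimensional subspaces of $L_p$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By a theorem of Pe\l czy\'nski and Rosenthal, every $n$-dimensional subspace of $L_p$ lies in a subspace of $L_p$ which is well isomorphic to $\ell_p^m$, where $m$ is bounded in terms of $n$. Figiel, Johnson and Schechtman showed that $m$ must be exponentially large if $p=1$ or $p=\infty$. For the other values of $p\ne2$ it has remained open whether a polynomial bound is possible. We show that it is not: for all $1<p<\infty$, $p\neq 2$, one needs $m\ge\exp(n^{c/\log\log n})$. The same lower bound holds if the larger subspace is merely required to have a good unconditional basis. No assumption on complementation is made.
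\end{abstract}

\section{Introduction}

Given $1\le p\le\infty$ and $K>1$, let $m_p(n,K)$ be the least integer $m$ such that for every $n$-dimensional subspace $E$ of $L_p=L_p(0,1)$ there is a space $F$ with
\begin{equation}\label{defm}
E\subset F\subset L_p,\qquad \dim F\le m,\qquad d\big(F,\ell_p^{\dim F}\big)\le K .
\end{equation}
Here $d$ is the Banach--Mazur distance. Pe\l czy\'nski and Rosenthal \cite{pr} proved that $m_p(n,K)$ is finite, and the problem of finding its order of growth goes back to their paper. Approximation by step functions gives
\begin{equation}\label{upper}
m_p(n,K)\le\exp\big(C(K)\,n\log n\big)\qquad(n\ge2).
\end{equation}
If one only asks for an isomorphic copy of $E$ inside $\ell_p^m$, then much more is true for finite $p$: by a theorem of Bourgain, Lindenstrauss and Milman \cite{blm}, one can take $m=n^{\max(1,p/2)}$ up to logarithmic factors. In (\ref{defm}), however, the space $E$ is not allowed to move. Figiel, Johnson and Schechtman \cite{fjs1,fjs2} discovered that this makes a great difference at the ends of the scale. They proved that $m_1(n,K)$ and $m_\infty(n,K)$ are at least exponential in $n$; for $p=1$ this is caused already by the span of $n$ Rademacher functions.

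For $1<p<\infty$ the Rademacher functions span a complemented subspace, and this obstruction disappears. Of course $m_2(n,K)=n$. For $p>2$, the size of the Euclidean subspaces of $\ell_p^m$ shows that $m_p(n,K)\ge c(p,K)n^{p/2}$, see \cite{bdgjn}. For a related quantity, the uniformity function in the uniform approximation property of $L_p$, lower bounds of order $n^{\max(p,p')/2}$ were obtained by Mascioni \cite{ma} and by Johnson and Pisier \cite{jp}, where $p'=p/(p-1)$. To our knowledge, no superpolynomial lower bound for $m_p(n,K)$ has been available for any $1<p<\infty$. We refer to \cite{js} for a survey of the finite dimensional structure of $L_p$.

The requirement on $F$ in (\ref{defm}) can be relaxed considerably. A basis $f_1,\dots,f_m$ is called $K$-unconditional if $\|\sum\pm t_if_i\|\le K\|\sum t_if_i\|$ for all scalars $t_i$ and all signs. Define $u_p(n,K)$ like $m_p(n,K)$, but demand only that $F$ has a $K$-unconditional basis, so that $u_p(n,K)\le m_p(n,K)$. Now $F$ may be Euclidean, or spanned by independent mean zero random variables, or, for $1<p<\infty$ and large $K$, by an arbitrary martingale difference sequence. It follows from \cite[Theorem 21]{fjs2} that $u_\infty(n,K)$ is still at least exponential. In this paper we prove that $u_p(n,K)$, and hence $m_p(n,K)$, exceeds every quasi-polynomial function of $n$ for each $1<p<\infty$ other than $2$.

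\section{Results}

The scalars may be real or complex.

\begin{theorem}\label{main}
Let $1<p<\infty$, $p\ne2$. There is a constant $C=C(p)$ with the following property. For every integer $k\ge1$ and every $K\ge2$ there is a subspace $E\subset L_p$ with
$$
\dim E\le(kK)^{Ck}
$$
such that every space $F$ with $E\subset F\subset L_p$ which has a $K$-unconditional basis satisfies
$$
\dim F\ge K^{2^k}.
$$
\end{theorem}

Keeping $K$ fixed and letting $k$ grow, we get the announced estimate.

\begin{theorem}\label{growth}
Let $1<p<\infty$, $p\ne2$. There is a constant $c=c(p)>0$ such that for every $K>1$ and all $n\ge n_0(p,K)$
$$
m_p(n,K)\ge u_p(n,K)\ge\exp\big(n^{c/\log\log n}\big).
$$
\end{theorem}

Together with the results of \cite{fjs1}, this shows that $p=2$ is the only exponent in $[1,\infty]$ for which $m_p(n,K)$ grows polynomially for some $K$. By (\ref{upper}), whose short proof we recall at the end of the paper, Theorem \ref{growth} determines $\log\log m_p(n,K)$ up to a factor $O(\log\log n)$. We do not know whether this factor can be removed.

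If instead $k$ is fixed and $K$ grows, then Theorem \ref{main} shows that polynomial dimension is incompatible even with an unconditional constant of size $n^{o(1)}$.

\begin{theorem}\label{poly}
Let $1<p<\infty$, $p\neq2$, and $A\ge1$. There is $\delta=\delta(p,A)>0$ such that for all large $n$ some $n$-dimensional subspace of $L_p$ is contained in no subspace of $L_p$ of dimension at most $n^A$ with an $n^\delta$-unconditional basis.
\end{theorem}

The space $E$ in Theorem \ref{main} is explicit. We take a random polynomial from a certain linear space of polynomials over a finite field, and $E$ is spanned by the random variables which depend only on its restriction to one axis-parallel line.

Since $F$ need not be well complemented, the expansion in a basis of $F$ does not extend to a well bounded operator on $L_p$, and arguments based on traces of such operators are not available. Our substitute is a rigidity property of $E$: on a suitable part of $E$, each coordinate functional of the basis behaves like a combination of a few point evaluations.

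\section{Proofs}

Theorems \ref{growth} and \ref{poly} follow quickly from Theorem \ref{main}; note that $E$ may be replaced by any larger space. For Theorem \ref{growth} we may assume $K\ge3$, and we take $k=\lfloor\log n/(2C\log\log n)\rfloor$. For large $n$ we have $kK\le(\log n)^2$, so $\dim E\le n$, while $K^{2^k}\ge\exp(n^{c/\log\log n})$ with $c=1/(4C)$. For Theorem \ref{poly} we fix $k$ with $2^k>2CkA$ and take $\delta=1/(2Ck)$, $K=n^\delta$. Then $\dim E\le k^{Ck}\sqrt n\le n$ for large $n$, and $K^{2^k}>n^A$.\\

The proof of Theorem \ref{main} has three parts. Lemmas \ref{line}--\ref{sub} establish the rigidity property. Lemma \ref{atoms} provides a function $W\in E$ which differs from the indicator of a single point by a combination of small functions of a special form. In Lemmas \ref{points} and \ref{small} we show that the basis vectors of $F$ correlate with translates of $W$, but not with these small functions. Hence they have high peaks at single points, and this forces their number to be large.

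We fix $p$ and put $r=\min(p,p')\in(1,2)$. Let $q$ be a prime, let $\F$ be the field with $q$ elements, and set
$$
\eta=q^{-(2-r)/16}.
$$
The symbols $\E$ and $\p$ refer to uniform distributions on finite sets, and $|\cdot|_s$ is the $\ell_s$ norm with respect to counting measure.

\begin{lemma}\label{line}
Let $c$ be a scalar function on the set of the $q^2$ affine maps $g:\F\to\F$, and put
$$
\alpha(x,z)=\sum_{g:\,g(x)=z}c(g),\qquad \kappa=\Big|\sum_gc(g)\Big|+|c|_r .
$$
Then for every $g$
\begin{equation}\label{l1}
\E_x|\alpha(x,g(x))-c(g)|\le\eta\kappa .
\end{equation}
Moreover, there are $s\ge0$ and $\rho:\F\to[0,\infty)$ with $(\E\rho^2)^{1/2}\le4\eta\kappa$ such that for all $x,z$
\begin{equation}\label{l2}
\big|\,|\alpha(x,\cdot)|_2-s\big|\le\rho(x),\qquad
|\alpha(x,z)|\le\max_{g:\,g(x)=z}|c(g)|+\rho(x).
\end{equation}
\end{lemma}

\noindent\emph{Proof:} We may assume $\kappa=1$. Two different affine maps agree in at most one point. Thus the left side of (\ref{l1}) is at most $|c|_1/q\le q^{1-2/r}\le\eta$.

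Let $\cH=\{g:|c(g)|\ge q^{-1/8}\}$. Write $c=c'+c''$ with $c'=c\one_{\cH}$, and correspondingly $\alpha=\alpha'+\alpha''$. Since $|c|_2\le|c|_r\le1$, we have
$$
\#\cH\le q^{1/4},\qquad |c'|_1\le q^{1/8},\qquad |c''|_2^2\le q^{-(2-r)/8}=\eta^2 .
$$
Expanding the square, we see that $\E_x|\alpha''(x,\cdot)|_2^2$ equals $|c''|_2^2$ plus $q^{-1}$ times the sum of $c''(g_1)\overline{c''(g_2)}$ over all pairs with different slopes. The corresponding sum over the pairs with equal slopes is nonnegative. Hence
$$
\E_x|\alpha''(x,\cdot)|_2^2\le\eta^2+\frac1q\Big|\sum_gc''(g)\Big|^2\le\eta^2+\frac{(1+q^{1/8})^2}{q}\le5\eta^2 .
$$
Let $B$ be the set of points at which two different members of $\cH$ agree, so that $\#B\le q^{1/2}$. Put $s=|c'|_2$ and $\rho(x)=|\alpha''(x,\cdot)|_2+q^{1/8}\one_B(x)$. Then $(\E\rho^2)^{1/2}\le\sqrt5\eta+q^{-1/8}\le4\eta$. For $x\notin B$ the nonzero entries of $\alpha'(x,\cdot)$ are exactly the numbers $c(g)$, $g\in\cH$, and for every $x$ we have $|\alpha'(x,\cdot)|_2\le q^{1/8}$. This gives (\ref{l2}). \hfill$\square$\\

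By a \emph{line} in $\F^N$ we mean a set obtained by fixing all coordinates but one. A polynomial is \emph{multi-affine} if it has degree at most one in each variable. By the Schwartz--Zippel lemma, two different multi-affine polynomials agree on at most a fraction $N/q$ of $\F^N$.

A \emph{local system} consists of a scalar function $\alpha$ on $\F^N\times\F$ and, for every line $\ell$, a scalar function $c_\ell$ on the affine maps $g:\ell\to\F$, such that
$$
\alpha(x,z)=\sum_{g:\,g(x)=z}c_\ell(g)\qquad\text{whenever }x\in\ell .
$$
On every line, Lemma \ref{line} yields $\kappa_\ell$, $s_\ell$ and $\rho_\ell$. We define
$$
\kappa(x)=|\alpha(x,\cdot)|_r+\sum_{\ell\ni x}\kappa_\ell,\qquad\nu(x)=|\alpha(x,\cdot)|_2,\qquad\bar\kappa=\E_x\kappa(x),\qquad\bar\nu=\E_x\nu(x),
$$
and $\mu(P)=\E_x\alpha(x,P(x))$ for multi-affine $P$. From now on $D$ is an integer with
\begin{equation}\label{D}
D\ge\max(N,100),\qquad\eta\le D^{-70};
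\end{equation}
in particular $q\ge D^{70}$. The \emph{list} of the local system is
$$
\cL=\big\{P\text{ multi-affine}:\ |\mu(P)|\ge\bar\kappa/(2D)\big\}.
$$
In the trivial case $\bar\kappa=0$ we put $\cL=\emptyset$.

The next lemma is proved by interpolating between two parallel slices. This device comes from the multilinearity test of Babai, Fortnow and Lund \cite{bfl}; for tests of this kind with small agreement see \cite{as,cms}.

\begin{lemma}\label{cover}
Let $\bar\kappa=1$. For all $x$ outside a set of probability at most $2D^{-10}$, every $z$ with $|\alpha(x,z)|\ge1/D$ is of the form $P(x)$ with $P\in\cL$.
\end{lemma}

\noindent\emph{Proof:} For $0\le j\le N$, a \emph{$j$-flat} is a set $Q$ obtained by fixing the last $N-j$ coordinates. For a multi-affine polynomial $P$ on $Q$ let $\mu_Q(P)=\E_{x\in Q}\alpha(x,P(x))$. Take two independent random points of $Q$ and pass from the first to the second by changing one coordinate at a time. Applying (\ref{l1}) twice at each step, we obtain
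\begin{equation}\label{const}
\E_{x\in Q}|\alpha(x,P(x))-\mu_Q(P)|\le2\eta\,\E_{x\in Q}\kappa(x).
\end{equation}
Put $\sigma=1/(8ND)\ge D^{-3}$ and $\theta_j=1/D-4j\sigma$. For a $j$-flat $Q$ let $\cL(Q)$ be the set of all $P$ with $|\mu_Q(P)|\ge\theta_j$. Then $\cL(\{x\})=\{z:|\alpha(x,z)|\ge1/D\}$ and $\cL(\F^N)=\cL$. We call a $j$-flat with $j<N$ \emph{exceptional} if some member of its list does not extend to a member of the list of the $(j+1)$-flat containing it. The assertion of the lemma holds at every point which lies in no exceptional flat.

We claim that a $(j+1)$-flat $Q$ with $\E_{x\in Q}\kappa(x)\le D^{11}$ contains fewer than $D^{-11}q$ exceptional $j$-flats. By Markov's inequality, the claim implies that the union of all exceptional flats has probability at most $2ND^{-11}\le2D^{-10}$, as required.

Write the points of $Q$ as $(w,t)\in\F^j\times\F$, and let $\ell(w)=\{w\}\times\F$. Let $T$ be the set of those $t$ for which $\F^j\times\{t\}$ is exceptional, and suppose that $\#T\ge D^{-11}q$. For each $t\in T$ choose a member $P_t$ of the list of this flat which does not extend. Let $(w,t)$ be uniformly distributed on $\F^j\times T$, so that $\E\kappa(w,t)\le D^{22}$. Consider the events
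$$
\kappa_{\ell(w)}\le D^{23},\qquad|\alpha((w,t),P_t(w))|\ge\theta_j-\sigma,\qquad\rho_{\ell(w)}(w,t)\le\sigma .
$$
The first one fails with probability at most $1/D$. By (\ref{const}), the second one fails with probability at most $2\eta D^{25}$. By Lemma \ref{line}, the probability that the first one holds and the third one fails is at most $4\eta D^{37}$. So all three hold with probability at least $1/2$.

Let $\cH(w)=\{g:|c_{\ell(w)}(g)|\ge\theta_j-2\sigma\}$ if $\kappa_{\ell(w)}\le D^{23}$, and $\cH(w)=\emptyset$ otherwise. Since $\theta_j-2\sigma\ge1/(2D)$, we have $\#\cH(w)\le4D^{48}\le J:=D^{49}$. Let $n(w,g)$ be the number of $t\in T$ with $g(w,t)=P_t(w)$. By (\ref{l2}) and the previous paragraph,
$$
\bar n:=\E_w\sum_{g\in\cH(w)}n(w,g)\ge\frac{\#T}{2}\ge2J .
$$
The Cauchy--Schwarz inequality now gives
$$
\E_w\sum_{g\in\cH(w)}n(w,g)\big(n(w,g)-1\big)\ge\frac{\bar n^2}{J}-\bar n\ge\frac{(\#T)^2}{8J}.
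$$
An affine map is determined by two of its values. Consequently there are $t\ne t'$ in $T$ with the following property. If $P$ is the multi-affine polynomial on $Q$ which extends both $P_t$ and $P_{t'}$, then $P|_{\ell(w)}\in\cH(w)$ for at least a fraction $1/(8J)$ of all $w$. For each such $w$ we have by (\ref{l1})
$$
\big|\E_{x\in\ell(w)}\alpha(x,P(x))\big|\ge\theta_j-2\sigma-\eta D^{23}\ge\theta_j-3\sigma .
$$
By (\ref{const}), for at least one such $w$ this average differs from $\mu_Q(P)$ by at most $16J\eta D^{11}\le\sigma$. Thus $|\mu_Q(P)|\ge\theta_{j+1}$, that is, $P\in\cL(Q)$. This contradicts the choice of $P_t$. \hfill$\square$

\begin{lemma}\label{approx}
For every local system we have $\#\cL<D^3$, and the function
$$
\tilde\alpha(x,z)=\sum_{P\in\cL:\,P(x)=z}\mu(P)
$$
satisfies
$$
|\alpha(x,\cdot)-\tilde\alpha(x,\cdot)|_2\le|\nu(x)-\bar\nu|+\tau(x),
$$
where $\tau\ge0$ and $(\E\tau^2)^{1/2}\le3D^{-(2-r)/4}\,\bar\kappa$.
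\end{lemma}

\noindent\emph{Proof:} We may assume $\bar\kappa=1$. Then $|\mu(P)|\le\bar\nu\le1$ for all $P$. Let $\cL'\subset\cL$ with $\#\cL'\le D^3$. By the Schwartz--Zippel lemma and (\ref{const}), outside a set of probability at most $D^6N/q+2\eta D^4\le2D^{-10}$ the values $P(x)$, $P\in\cL'$, are distinct and
$$
\sum_{P\in\cL'}|\alpha(x,P(x))-\mu(P)|\le1/D .
$$
One of these points has $\kappa(x)\le2$, and therefore $\sqrt{\#\cL'}/(2D)\le\nu(x)+1/D\le3$. Thus $\#\cL'\le36D^2<D^3$. It follows that $\#\cL<D^3$, and we may take $\cL'=\cL$.

Let $B$ be the union of the set just excluded and the set excluded in Lemma \ref{cover}, so that $\p(B)\le4D^{-10}$. Let $x\notin B$. The entries $\alpha(x,z)$ with $z\notin\{P(x):P\in\cL\}$ have modulus less than $1/D$, so their $\ell_2$ norm is at most $a(x):=(D^{r-2}\kappa(x)^r)^{1/2}$. Hence
$$
|\alpha(x,\cdot)-\tilde\alpha(x,\cdot)|_2\le\frac1D+\min(\nu(x),a(x))\le|\nu(x)-\bar\nu|+\frac1D+\min(1,a(x)).
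$$
For $x\in B$ the left side is at most $\nu(x)+\#\cL\le|\nu(x)-\bar\nu|+D^3$. So we can take $\tau=1/D+\min(1,a)+D^3\one_B$. The bound for $\tau$ follows from $\min(1,a)^2\le a^{2/r}=D^{-(2-r)/r}\kappa$. \hfill$\square$\\

We can now define the space $E$. Let $k$ and $K$ be given, and put
$$
\gamma=\min\Big(\frac1r-\frac12,\,1-\frac1r\Big),\qquad h=\lceil2/\gamma\rceil+1,\qquad N=h+2kh^2 .
$$
Let $R=C_0K$, where $C_0=C_0(p)\ge1$ is the constant needed for (\ref{kh}) below. Let
\begin{equation}\label{Dchoice}
D=\big\lceil(100NR^2)^{4/(2-r)}\big\rceil,
\end{equation}
and let $q$ be the least prime for which (\ref{D}) holds. By Bertrand's postulate, $q\le(kK)^{C_1}$ with $C_1=C_1(p)$.

Let $Y$ be the vector space of all families $y=(y_\iota)_{\iota\in\{0,1\}^k}$ of column vectors $y_\iota\in\F^h$. We identify its $q^{h2^k}$ points with disjoint subintervals of $(0,1)$ of length $1/\#Y$, so that functions on $Y$ become elements of $L_p$. We write the points of $\F^N$ as $x=(u,M)$, where $u\in\F^h$ is a row vector and $M=(M_j^0,M_j^1)_{1\le j\le k}$ consists of $2k$ matrices of size $h\times h$. The entries of $u$ form \emph{block} $0$, and the entries of $M_j^0,M_j^1$ form block $j$. For $y\in Y$ put
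$$
y[M]=\sum_{\iota\in\{0,1\}^k}M_1^{\iota_1}M_2^{\iota_2}\cdots M_k^{\iota_k}y_\iota\in\F^h,\qquad P_y(x)=u\,y[M]\in\F .
$$
Every $P_y$ is multi-affine. We define $E$ as the linear span of the indicators of the sets
$$
\{y\in Y:\ P_y|_\ell=g\},\qquad\ell\text{ a line},\quad g:\ell\to\F\text{ affine}.
$$
Then $\dim E\le Nq^{N+1}\le(kK)^{Ck}$. The space $E$ contains the constants and the functions $y\mapsto\one\{P_y(x)=z\}$. It also contains the functions $y\mapsto\one\{y[M]=v\}$, $v\in\F^h$, because
\begin{equation}\label{uav}
\E_u\one\{P_y(u,M)=uv\}=q^{-1}+(1-q^{-1})\one\{y[M]=v\}.
\end{equation}
Every linear functional $\varphi$ on $E$ defines a local system by
$$
\alpha(x,z)=\varphi\big(\one\{P_y(x)=z\}\big),\qquad c_\ell(g)=\varphi\big(\one\{P_y|_\ell=g\}\big).
$$

\begin{lemma}\label{sub}
For the local system of a linear functional on $E$, every member of $\cL$ is of the form $P_y$ with $y\in Y$.
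\end{lemma}

\noindent\emph{Proof:} Fix a block. For $s\in\F\setminus\{0\}$ let $s\cdot x$ arise from $x$ by multiplying this block by $s$. Since $P_y(s\cdot x)=sP_y(x)$, we have $\alpha(s\cdot x,sz)=\alpha(x,z)$. So the action $P(x)\mapsto s^{-1}P(s\cdot x)$ of $\F\setminus\{0\}$ preserves $\mu$, and hence $\cL$. By Lemma \ref{approx}, every $P\in\cL$ is fixed by at least $(q-1)/D^3>N$ values of $s$. A monomial of degree $d$ in the block is multiplied by $s^{d-1}$, and for $d\ne1$ the equation $s^{d-1}=1$ has at most $N$ solutions. Thus every $P\in\cL$ is a linear form in each block.

Next let $1\le j\le k$, and let $G$ be the $h\times h$ identity matrix with one additional entry $1$ off the diagonal. Multiply the matrices (or the vector) of block $j-1$ by $G$ from the right, and the matrices of block $j$ by $G^{-1}$ from the left. This substitution has order $q$. It leaves every $P_y$, and hence $\alpha$, unchanged, and it preserves linearity in each block. So it permutes $\cL$. As $q$ is a prime exceeding $\#\cL$, it fixes every $P\in\cL$.

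Let $\Gamma$ be an $h\times h$ matrix of coefficients of $P$, obtained by varying the column index in block $j-1$ and the row index in block $j$ while all other indices are fixed. We have shown that $G\Gamma G^{-1}=\Gamma$ for all $G$ as above. Hence $\Gamma$ is a multiple of the identity. Since this holds for every $j$, a monomial can occur in $P$ only if these $k$ pairs of indices match, and its coefficient then depends only on $\iota$ and on the column index in block $k$. This means that $P=P_y$ for some $y$. \hfill$\square$\\

Consider the function
$$
W(y)=\p_M\big(y[M]=0\big),\qquad y\in Y.
$$
All its translates belong to $E$. Write $e(z)=\exp(2\pi iz/q)$ for $z\in\F$. By an \emph{atom} we mean a function on $Y$ of the form
\begin{equation}\label{atom}
\Psi(y)=\chi(y)\,\psi(\Pi y),
\end{equation}
where $\chi$ is a character of $Y$ and, for some integer $d\ge h$, the map $\Pi:Y\to\F^{2d+1}$ is linear and $|\psi|\le q^{-d}$. We compare $W$ with $\one_{\{0\}}$ through a chain of small steps, in the spirit of the comparison of traces in the work of Enflo \cite{en} and Szankowski \cite{sz}.

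\begin{lemma}\label{atoms}
We have $W(y)\le kq^{-h}$ for $y\ne0$. The function $W-\one_{\{0\}}$ is a linear combination of atoms in which the absolute values of the coefficients add up to at most $5hk$.
\end{lemma}

\noindent\emph{Proof:} Put $y^{(k)}=y$ and $y^{(j-1)}_\iota=M_j^0y^{(j)}_{\iota0}+M_j^1y^{(j)}_{\iota1}$ for $\iota\in\{0,1\}^{j-1}$, so that $y^{(0)}=y[M]$. Let $B_j(y)$ be the $2h\times2^{j-1}$ matrix whose columns are obtained by placing $y^{(j)}_{\iota0}$ above $y^{(j)}_{\iota1}$. If the blocks $j+1,\dots,k$ are fixed, then $B_j(y)$ is linear in $y$, and $y^{(j-1)}$ vanishes with probability $q^{-h\rk B_j(y)}$. Hence
$$
W(y)-\one\{y=0\}=\sum_{j=1}^k\E_M\Big(q^{-h\rk B_j(y)}-\one\{B_j(y)=0\}\Big).
$$
This proves the first assertion. For the second one, let $B=B(y)$ be any matrix with $2h$ rows which is linear in $y$. We use the decomposition
\begin{equation}\label{tele}
q^{-h\rk B}-\one\{B=0\}=\sum_{d=h}^{3h-1}q^{-d\rk B}\big(1-q^{-\rk B}\big)+\big(q^{-3h\rk B}-\one\{B=0\}\big).
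\end{equation}
Let $a,a_1,a_2,\dots$ be random row vectors and $b,b_1,b_2,\dots$ random column vectors of the appropriate lengths, all independent. Then $\E\,e(aBb)=\p(aB=0)=q^{-\rk B}$. For fixed $s,t\in\F^d$ the vectors $a_l+s_la$ and $b_l+t_lb$ are again uniformly distributed, and they are independent of each other and of $a,b$. Therefore
\begin{align*}
q^{-d\rk B}\big(1-q^{-\rk B}\big)
&=\E\,\big(1-e(aBb)\big)\,\E_{s,t\in\F^d}\,e\Big(\sum_{l=1}^d(a_l+s_la)B(b_l+t_lb)\Big)\\
&=2\,\E\,e\Big(\sum_{l=1}^da_lBb_l\Big)\,\psi\big(aBb,\,(aBb_l)_{l\le d},\,(a_lBb)_{l\le d}\big),
\end{align*}
where
$$
\psi(z,z',z'')=\frac{1-e(z)}2\prod_{l=1}^d\E_{s,t\in\F}\,e(sz'_l+tz''_l+stz).
$$
This function vanishes for $z=0$. For $z\ne0$ each factor of the product has modulus $1/q$, since averaging over $s$ leaves a single value of $t$. So each of the $2h$ terms of the sum in (\ref{tele}) is twice an average of atoms.

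The last term in (\ref{tele}) is the expectation of $\one\{a_1B=\dots=a_{3h}B=0\}-\one\{B=0\}$. This difference vanishes if $a_1,\dots,a_{3h}$ span $\F^{2h}$, and they fail to do so with probability at most $q^{2h}q^{-3h}=q^{-h}$. The indicator of a subspace of $Y$ is an average of characters $\chi$, and $q^{-h}\chi$ is an atom. Thus the coefficients needed for (\ref{tele}) add up to at most $4h+2\le5h$. \hfill$\square$\\

Now let $E\subset F\subset L_p$, and let $f_1,\dots,f_m$ be a $K$-unconditional basis of $F$. Let $Z$ be the lattice $\mathbb C^m$ with the norm
$$
\|t\|_Z=\Big\|\Big(\sum_{i=1}^m|t_if_i|^2\Big)^{1/2}\Big\|_p,
$$
and let $Z^*$ be its dual with respect to $\langle t,t^*\rangle=\sum t_it_i^*$. By Khintchine's inequality,
\begin{equation}\label{kh}
R^{-1}\|t\|_Z\le\Big\|\sum_{i=1}^m t_if_i\Big\|_p\le R\|t\|_Z
\end{equation}
if $C_0(p)$ is large enough. (If $F$ is real, treat the real and imaginary parts of $t$ separately.) For $f\in E$ let $Uf$ be the vector of coefficients of $f$ in the basis, and for any function $f$ on $Y$ let $Vf=(\int f_if)_{i\le m}$. Then
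\begin{equation}\label{UV}
\|Uf\|_Z\le R\|f\|_p,\qquad\|Vf\|_{Z^*}\le R\|f\|_{p'},\qquad\langle Uf,V\tilde f\rangle=\int f\tilde f .
\end{equation}
Absolute values and powers of vectors are taken coordinatewise. For scalars we have $(\sum|z_j|^2)^{1/2}\le2\,\E|\sum\pm z_j|$. Hence, for every partition of $Y$ into sets $A$ with $\one_A\in E$,
\begin{equation}\label{sq}
\Big\|\Big(\sum_A|U\one_A|^2\Big)^{1/2}\Big\|_Z\le2R,\qquad\Big\|\Big(\sum_A|V\one_A|^2\Big)^{1/2}\Big\|_{Z^*}\le2R .
\end{equation}

If $p<2$ put $(X,S,S')=(Z,U,V)$, and if $p>2$ put $(X,S,S')=(Z^*,V,U)$. In both cases $\|Sf\|_X\le R\|f\|_r$ for $f\in E$. Moreover $X$ is $r$-convex and $2$-concave with constants one, that is,
\begin{equation}\label{conv}
\Big\|\Big(\sum_j|\xi_j|^r\Big)^{1/r}\Big\|_X\le\Big(\sum_j\|\xi_j\|_X^r\Big)^{1/r},\qquad
\Big(\sum_j\|\xi_j\|_X^2\Big)^{1/2}\le\Big\|\Big(\sum_j|\xi_j|^2\Big)^{1/2}\Big\|_X
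\end{equation}
for all $\xi_j\in X$. For $p<2$ this is Minkowski's inequality. For $p>2$, Minkowski's inequality shows that $Z$ is $p$-concave and $2$-convex, and (\ref{conv}) follows by duality \cite[Proposition 1.d.4]{lt}.

\begin{lemma}\label{points}
There are $y_1,\dots,y_m\in Y$ such that, with $W_i(y)=W(y-y_i)$, the numbers $t_i=(UW_i)_i$ and $t_i^*=(VW_i)_i$ satisfy
$$
\|t\|_Z\le2R,\qquad\sum_{i=1}^m|t_it_i^*|\ge\frac1{4D^3}.
$$
\end{lemma}

\noindent\emph{Proof:} We have $W_i(y)=\E_M\one\{y[M]=y_i[M]\}$. Thus (\ref{sq}), applied to the partitions of $Y$ according to the value of $y[M]$, gives $\|t\|_Z\le2R$ and $\|t^*\|_{Z^*}\le2R$ for every choice of the points $y_i$.

For $1\le i\le m$ consider the local system of the functional $f\mapsto(Sf)_i$, and denote the associated objects by $\alpha_i,\tilde\alpha_i,\mu_i,\cL_i$. In this proof, $\kappa_\ell$, $\bar\kappa$, $\rho_\ell(x)$, $\nu(x)$, $\bar\nu$ and $\tau(x)$ stand for the vectors whose $i$-th coordinate belongs to the $i$-th system. The first inequality in (\ref{conv}) shows that $\|(\sum_A|S\one_A|^r)^{1/r}\|_X\le R$ for every partition as in (\ref{sq}). Hence
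$$
\|\kappa_\ell\|_X\le2R,\qquad\|\bar\kappa\|_X\le(2N+1)R\le3NR .
$$
By the second inequality in (\ref{conv}) and Lemmas \ref{line} and \ref{approx},
$$
\E_{x\in\ell}\|\rho_\ell(x)\|_X\le8\eta R,\qquad\E_x\|\tau(x)\|_X\le9NR\,D^{-(2-r)/4}.
$$
For $x,x'\in\ell$ we have $|\nu(x)-\nu(x')|\le\rho_\ell(x)+\rho_\ell(x')$ by (\ref{l2}). Changing one coordinate at a time, we get $\E_x\|\nu(x)-\bar\nu\|_X\le16N\eta R$. So Lemma \ref{approx} yields
\begin{equation}\label{err}
\E_x\Big\|\big(|\alpha_i(x,\cdot)-\tilde\alpha_i(x,\cdot)|_2\big)_{i\le m}\Big\|_X\le25NR\,D^{-(2-r)/4}\le\frac1{4R},
\end{equation}
where we used (\ref{Dchoice}).

Let $\beta_i(x,z)$ be the $i$-th coordinate of $S'\one\{P_y(x)=z\}$. By (\ref{UV}),
$$
\E_x\sum_{i=1}^m\sum_{z\in\F}\alpha_i(x,z)\beta_i(x,z)=1 .
$$
By the Cauchy--Schwarz inequality in $z$, (\ref{sq}) and (\ref{err}), replacing $\alpha_i$ by $\tilde\alpha_i$ changes the left side by at most $1/2$. Therefore
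$$
\sum_{i=1}^m\sum_{P\in\cL_i}|\mu_i(P)|\,\big|\E_x\beta_i(x,P(x))\big|\ge\frac12 .
$$
Using Lemma \ref{sub}, choose $y_i$ so that $P_{y_i}$ gives the largest term of the inner sum; if $\cL_i$ is empty, take $y_i=0$. By (\ref{uav}),
$$
\Phi_i(y):=\E_x\one\{P_y(x)=P_{y_i}(x)\}=q^{-1}+(1-q^{-1})W_i(y).
$$
Since $\#\cL_i<D^3$, $\|U1\|_Z\le R$ and $\|V1\|_{Z^*}\le R$, we conclude that
$$
\frac1{2D^3}\le\sum_{i=1}^m\big|(U\Phi_i)_i\,(V\Phi_i)_i\big|\le\sum_{i=1}^m|t_it_i^*|+\frac{5R^2}q .
$$
As $R^2\le D$ and $q\ge D^{70}$, the lemma follows. \hfill$\square$

\begin{lemma}\label{small}
Let $y_i$ and $t_i$ be as in Lemma \ref{points}. Then for every atom $\Psi$
$$
\Lambda:=\sum_{i=1}^m|t_i|\,\Big|\int f_i\,\Psi(\cdot-y_i)\Big|\le\frac{4R^2}q .
$$
\end{lemma}

\noindent\emph{Proof:} Write $\Psi$ as in (\ref{atom}) and put $H=q^{2d+1}$. Then
\begin{equation}\label{gain}
q^{-d}H^{1/2}=q^{1/2},\qquad q^{-d}H^{1-1/r}\le q^{1/2}H^{-\gamma}\le q^{-1},
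\end{equation}
and
\begin{equation}\label{transl}
\Psi(y-y_i)=\overline{\chi(y_i)}\,\chi(y)\,\psi(\Pi y-\Pi y_i).
\end{equation}
Below, $s$ runs through the $H$ elements of $\F^{2d+1}$.

Suppose first that $p>2$, so that $p'=r$. Let $A_s=\{y:\Pi y=s\}$. By (\ref{transl}), the $i$-th integral has modulus at most $q^{-d}\sum_s|(V(\chi\one_{A_s}))_i|$. Hence by (\ref{UV}), H\"older's inequality and (\ref{gain})
$$
\Lambda\le2R^2q^{-d}\sum_s\|\one_{A_s}\|_r\le2R^2q^{-d}H^{1-1/r}\le2R^2/q .
$$

Now suppose that $p<2$, so that $p=r$. Let $I_s=\{i:\Pi y_i=s\}$. For $i\in I_s$ the functions (\ref{transl}) coincide up to constant factors of modulus one, and they are bounded by $q^{-d}$. So (\ref{UV}) gives
\begin{equation}\label{p2}
\Lambda\le Rq^{-d}\sum_s\|t\one_{I_s}\|_Z\le Rq^{-d}H^{1/p'}\Big(\sum_s\|t\one_{I_s}\|_Z^p\Big)^{1/p}.
\end{equation}
Put $\ve=kq^{-h}$. We shall show that
\begin{equation}\label{lp}
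\Big(\sum_s\|t\one_{I_s}\|_Z^p\Big)^{1/p}\le2R\big(1+H^{1/2-1/p'}\ve^\gamma\big).
\end{equation}
Since $\ve^\gamma\le q^{-(h-1)\gamma}\le q^{-2}$, the lemma then follows from (\ref{gain}) and (\ref{p2}).

For $\omega\in(0,1)$ and $\xi\in\mathbb C^m$ write $\|\xi\|_\omega=(\sum_i|\xi_if_i(\omega)|^2)^{1/2}$, so that $\|\xi\|_Z^p=\int_0^1\|\xi\|_\omega^p\,d\omega$. Let $\xi(M,v)=U\one\{y[M]=v\}$. Then
\begin{equation}\label{xi}
t_i=\E_M\,\xi_i(M,y_i[M]),\qquad\sum_v\|\xi(M,v)\|_Z^p\le R^p .
\end{equation}
Fix $\omega$. By the duality between $\ell_p(\ell_2)$ and $\ell_{p'}(\ell_2)$ there are $w_i\ge0$ such that
$$
\sum_s|w\one_{I_s}|_2^{p'}\le1,\qquad\Big(\sum_s\|t\one_{I_s}\|_\omega^p\Big)^{1/p}=\sum_iw_i|t_if_i(\omega)| .
$$
For $y\in Y$ put $a_y=\sum_{i:\,y_i=y}w_i^2$, and let $a=\sum_ya_y$. Indices with the same $y_i$ lie in the same set $I_s$, so $\sum_ya_y^{p'/2}\le1$. By H\"older's inequality, $a\le H^{1-2/p'}$. Using (\ref{xi}) and grouping the indices according to the value of $y_i[M]$, we get
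\begin{align}
\Big(\sum_s\|t\one_{I_s}\|_\omega^p\Big)^{1/p}
&\le\E_M\sum_v\|\xi(M,v)\|_\omega\Big(\sum_{y:\,y[M]=v}a_y\Big)^{1/2}\nonumber\\
&\le\Big(\E_M\sum_v\|\xi(M,v)\|_\omega^p\Big)^{1/p}\,\Sigma^{1/p'},\label{hold}
\end{align}
where, with $\lambda=p'/2-1>0$,
$$
\Sigma=\E_M\sum_v\Big(\sum_{y:\,y[M]=v}a_y\Big)^{p'/2}=\sum_ya_y\,\E_M\big(a_y+b_y(M)\big)^\lambda,\qquad
b_y(M)=\sum_{\substack{y'\ne y\\y'[M]=y[M]}}a_{y'} .
$$
We have $0\le b_y\le a$, and $\E_Mb_y\le\ve a$ by Lemma \ref{atoms}. Hence $\E_Mb_y^\lambda\le a^\lambda\ve^{\min(\lambda,1)}=a^\lambda\ve^{\gamma p'}$. It follows that $\Sigma\le2^\lambda(1+a^{p'/2}\ve^{\gamma p'})$, and so
$$
\Sigma^{1/p'}\le2\big(1+H^{1/2-1/p'}\ve^\gamma\big).
$$
This bound does not depend on $\omega$. We raise (\ref{hold}) to the power $p$, integrate over $\omega$ and apply (\ref{xi}). The result is (\ref{lp}). \hfill$\square$\\

It remains to combine these estimates. Recall that $t_i^*=\int f_iW_i$. By Lemmas \ref{atoms}, \ref{points} and \ref{small},
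$$
\sum_{i=1}^m|t_i|\,\Big|\int f_i\one_{\{y_i\}}\Big|\ge\frac1{4D^3}-5hk\,\frac{4R^2}{q}\ge\frac1{8D^3}.
$$
On the other hand $|t_i|\,\|f_i\|_p\le\|t\|_Z\le2R$, so by H\"older's inequality every term on the left is at most $2R(\#Y)^{-1/p'}$. Since $h/p'\ge h\gamma\ge2$ and $16RD^3\le q$, we arrive at
$$
m\ge\frac{q^{h2^k/p'}}{16RD^3}\ge q^{2^{k+1}-1}\ge K^{2^k}.
$$
This proves Theorem \ref{main}. \hfill$\square$\\

Finally we recall the standard argument for the upper bound (\ref{upper}), which was used in the remark after Theorem \ref{growth}. Choose $0<\ve<1$ with $(1+\ve)/(1-\ve)\le K$. Let $g_1,\dots,g_n$ be an Auerbach basis of an $n$-dimensional space $E\subset L_p$, and extend its coordinate functionals to functionals $g_i^*$ of norm one on $L_p$. Put $G=\sum|g_i|$, so that $\|G\|_p\le n$. The support of $G$ can be divided into at most $(5n^2/\ve)^{2n}$ sets $A$, on each of which every function $g_i/G$ varies by at most $\ve/n^2$. The functions $G\one_A$ span a space $F_0$ isometric to $\ell_p^{\dim F_0}$, and there are $\tilde g_i\in F_0$ with $\|g_i-\tilde g_i\|_p\le\ve/n$. The operator
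$$
Tf=f+\sum_{i=1}^ng_i^*(f)(\tilde g_i-g_i)
$$
has distance at most $\ve$ from the identity and maps $E$ into $F_0$. Thus $F=T^{-1}F_0$ contains $E$ and is $K$-isomorphic to $\ell_p^{\dim F}$, which gives (\ref{upper}).

\begin{thebibliography}{99}

\bibitem{as} S.~Arora and M.~Sudan. Improved low-degree testing and its applications. \emph{Combinatorica} 23 (2003), 365--426.

\bibitem{bfl} L.~Babai, L.~Fortnow and C.~Lund. Non-deterministic exponential time has two-prover interactive protocols. \emph{Comput. Complexity} 1 (1991), 3--40.

\bibitem{bdgjn} G.~Bennett, L.~E.~Dor, V.~Goodman, W.~B.~Johnson and C.~M.~Newman. On uncomplemented subspaces of $L_p$, $1<p<2$. \emph{Israel J. Math.} 26 (1977), 178--187.

\bibitem{blm} J.~Bourgain, J.~Lindenstrauss and V.~Milman. Approximation of zonoids by zonotopes. \emph{Acta Math.} 162 (1989), 73--141.

\bibitem{cms} A.~Chiesa, P.~Manohar and I.~Shinkar. On axis-parallel tests for tensor product codes. \emph{Theory Comput.} 16 (2020).

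\bibitem{en} P.~Enflo. A counterexample to the approximation problem in Banach spaces. \emph{Acta Math.} 130 (1973), 309--317.

\bibitem{fjs1} T.~Figiel, W.~B.~Johnson and G.~Schechtman. Factorizations of natural embeddings of $l_p^n$ into $L_r$, I. \emph{Studia Math.} 89 (1988), 79--103.

\bibitem{fjs2} T.~Figiel, W.~B.~Johnson and G.~Schechtman. Factorizations of natural embeddings of $l_p^n$ into $L_r$, II. \emph{Pacific J. Math.} 150 (1991), 261--277.

\bibitem{jp} W.~B.~Johnson and G.~Pisier. The proportional UAP characterizes weak Hilbert spaces. \emph{J. London Math. Soc. (2)} 44 (1991), 525--536.

\bibitem{js} W.~B.~Johnson and G.~Schechtman. Finite dimensional subspaces of $L_p$. In: \emph{Handbook of the Geometry of Banach Spaces, Vol.~I}, North-Holland, Amsterdam, 2001, 837--870.

\bibitem{lt} J.~Lindenstrauss and L.~Tzafriri. \emph{Classical Banach Spaces II. Function Spaces.} Springer, Berlin, 1979.

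\bibitem{ma} V.~Mascioni. Some remarks on the uniform approximation property in Banach spaces. \emph{Studia Math.} 96 (1990), 243--253.

\bibitem{pr} A.~Pe\l czy\'nski and H.~P.~Rosenthal. Localization techniques in $L^p$ spaces. \emph{Studia Math.} 52 (1975), 263--289.

\bibitem{sz} A.~Szankowski. On the uniform approximation property in Banach spaces. \emph{Israel J. Math.} 49 (1984), 343--359.

\end{thebibliography}

\end{document}
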